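\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,a4wide,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\pd}{\partial}
\newcommand{\cd}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conds*}{Conditions}
\newtheorem*{props*}{Properties}

\title[Fillings and derivative estimates]{Fillings and derivative estimates for immersed $(m+1)$-convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed, immersed, $(m+1)$-convex hypersurface of $\R^{n+1}$, $0\leq m\leq n-2$, bounds a unique immersed manifold, and that this manifold is built from handles of index at most $m$. The same holds in Riemannian backgrounds with a lower curvature bound, and the range of $m$ is sharp. This extends the classification which Huisken and Sinestrari obtained by surgery when $m=1$. We deduce non-collapsing and pointwise derivative estimates for flows by convex speeds, under the hypotheses of the cylindrical estimate of Andrews and Langford.
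\end{abstract}

\maketitle

\section{Introduction}

Let $X_0:M\to\R^{n+1}$ be an immersion of a closed manifold of dimension $n\geq2$, with unit normal $\nu$, Weingarten map $\WW$ and principal curvatures $\kappa_1\leq\dots\leq\kappa_n$. We call $X_0$ \emph{$(m+1)$-convex} if $\kappa_1+\dots+\kappa_{m+1}>0$. One way to study such a hypersurface is to deform it by a flow
\begin{equation}\label{eq:CF}\tag{CF}
\pd_tX=-F\nu\,,\qquad X(\cdot,0)=X_0\,.
\end{equation}
Here $F=f(\kappa_1,\dots,\kappa_n)$, where $f$ is smooth, positive and symmetric on an open symmetric set $\Gamma\subset\R^n$, and has positive partial derivatives. We always assume the following.

\begin{conds*}\mbox{}
\begin{enumerate}[(i)]
\item $\Gamma$ is a convex cone containing $(1,\dots,1)$, and $f$ is homogeneous of degree one, with $f(1,\dots,1)=1$;
\item $f$ is convex.
\end{enumerate}
\end{conds*}

The solution exists on a finite maximal interval $[0,T)$. Its regions of large curvature are described by the following results of Andrews--Langford--McCoy \cite{ALM14} and Andrews--Langford \cite{AL}.

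\begin{thm}[Convexity and Cylindrical Estimates]\label{thm:known}
For every $\eps>0$ there is a constant $C_\eps$ such that $\kappa_1\geq-\eps F-C_\eps$ on $M\times[0,T)$. If $X_0$ is $(m+1)$-convex, with $0\leq m\leq n-2$, then also
\[
\kappa_1+\dots+\kappa_{m+1}\geq(c_m^{-1}-\eps)F-C_\eps\,,
\]
where $c_m$ is the speed of the unit cylinder $\R^m\times S^{n-m}$.
\end{thm}

For the mean curvature flow with $m=1$, these estimates are the first step in the surgery programme of Huisken and Sinestrari \cite{HS}. The second step is a pointwise estimate for the derivatives of the curvature. The outcome is that a $2$-convex hypersurface bounds an immersed handlebody. We shall prove both the topological conclusion and the derivative estimate for all $0\leq m\leq n-2$, but in the opposite order: the first is obtained without a flow, and is then used to prove the second.

A \emph{filling} of an immersion $X_0:M\to N^{n+1}$ is a compact manifold $\Omega$ with $\pd\Omega=M$ and no closed components, together with an immersion $\iota:\Omega\to N$ which extends $X_0$ and for which $\nu$ is the outer normal.

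\begin{thm}[Filling Theorem]\label{thm:fill}
Let $0\leq m\leq n-2$ and $\lambda\geq0$. Let $N^{n+1}$ be a complete Riemannian manifold whose sectional curvatures satisfy
\[
\sum_{i=1}^{m+1}\sec(e_0\wedge e_i)\geq-(m+1)\lambda^2
\]
for all orthonormal $e_0,\dots,e_{m+1}$. Let $X_0:M\to N$ be an immersion of a closed $n$-manifold with
\[
\kappa_1+\dots+\kappa_{m+1}>(m+1)\lambda\,.
\]
Then $X_0$ has a filling $\Omega$. It is unique up to a diffeomorphism which fixes $M$ and commutes with the immersions, and it has a handle decomposition with handles of index at most $m$.
\end{thm}

The theorem is false for $m=n-1$. Indeed, a thin tube $S^{n-1}\times S^1$ about a round $S^{n-1}\subset\R^{n+1}$ is mean convex, and so is the immersion which covers its circle factor twice. Counting preimages shows that a filling of the latter would be a covering of $S^{n-1}\times D^2$. The circle factor would then lift to a closed curve, which it does not.

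In Euclidean space we obtain a complete classification.

\begin{cor}\label{cor:class}
Let $0\leq m\leq n-2$. A closed $n$-manifold has an $(m+1)$-convex immersion in $\R^{n+1}$ if and only if it bounds a compact parallelisable manifold built from handles of index at most $m$. Moreover, every closed immersed hypersurface of $\R^{n+1}$ with positive scalar curvature has a filling.
\end{cor}

For example, the exotic $8$-sphere carries metrics of positive scalar curvature \cite{GL} and immerses in $\R^9$, but it bounds no parallelisable manifold \cite{KM}. So none of these immersions has positive scalar curvature.

We return to \eqref{eq:CF}. Inside the filling an immersed solution becomes an embedded one, and so it has an \emph{inscribed radius} $\bar r(x,t)$. This is the radius of the largest ball which lies in the enclosed region and touches the solution at $(x,t)$.

\begin{thm}[Derivative Estimate]\label{thm:DE}
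Let $X$ be a solution of \eqref{eq:CF} with $X_0$ immersed and $(m+1)$-convex, $0\leq m\leq n-2$. Then $X$ lifts to a family of embeddings in the filling of $X_0$, and there are constants $\alpha>0$ and $C_l<\infty$, depending on $f$ and $X_0$, such that
\[
\bar r\geq\frac{\alpha}{F}\qquad\text{and}\qquad|\cd^l\WW|\leq C_lF^{l+1}\quad(l\geq1)\qquad\text{on }M\times[0,T)\,.
\]
\end{thm}

\begin{cor}\label{cor:blowup}
Let $X$ be as in Theorem \ref{thm:DE}, and let $(x_j,t_j)$ be any sequence with $F(x_j,t_j)\to\infty$. After parabolic rescaling by $F(x_j,t_j)$, a subsequence converges smoothly to a complete ancient solution. This solution bounds convex regions and satisfies $\bar rF\geq\alpha$ and $\kappa_1+\dots+\kappa_{m+1}\geq c_m^{-1}F$.
\end{cor}

The case $m=0$ of Theorem \ref{thm:fill} goes back to Hadamard. In curved spaces it is due to Eschenburg \cite{Es}, following an idea of Gromov, and to Andrews \cite{An94}, who used a curvature flow. The Euclidean case $m=1$ is in \cite{HS}. Gromov \cite[\S$\frac12$]{Gr} fills Euclidean immersions for which the number of positive principal curvatures exceeds half the ambient dimension, which covers $m<\frac{n-1}{2}$. When the domain is given in advance, its handle decomposition is due to Sha \cite{Sh86} and Wu \cite{Wu} for $\lambda=0$, and to Brendle and Huisken \cite{BH} for $m=1$. The new assertion is that the domain exists. We build it by pushing the hypersurface inwards, as Gromov and Eschenburg do, and the difficulty is that the front passes through changes of topology. The known flows with surgery in curved spaces \cite{BH}, or for larger $m$ \cite{Sz}, assume embeddedness. We do not construct a flow with surgery here.

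Bourni and Langford \cite[\S4]{BL} record the derivative estimate for convex speeds as unknown, even when $m=1$. For the mean curvature flow, the argument of \cite{HS} requires $\frac1{n-m}<\frac3{n+2}$, while Lambert and M\"ader-Baumdicker \cite{LM} treat solutions which are assumed to have a filling. The two-point maximum principle of \cite{ALM13} bounds the inscribed radius for concave speeds, but not for convex ones. Our proof of Theorem \ref{thm:DE} uses an induction on scales, as in Perelman \cite{Pe}, Brendle--Huisken \cite{BH} and Lynch \cite{LyT}, with the non-collapsing estimate included in the induction.

\section{Preliminaries}\label{sec:prelims}

\subsection*{Partial fillings}
Assume the hypotheses of Theorem \ref{thm:fill}, and choose $\lambda'>\lambda$ with $\kappa_1+\dots+\kappa_{m+1}\geq(m+1)\lambda'$. Write $\gamma_p(t):=\exp(-t\nu(p))$ for $p\in M$. Fix $\delta>0$ so small that $(p,t)\mapsto\gamma_p(t)$ immerses $M\times[0,10\delta]$, with $(m+1)$-convex slices.

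For $r\geq10\delta$, an \emph{$r$-filling} is a manifold $Y$ with boundary $M$, together with an immersion $\iota:Y\to N$, such that in the pulled-back metric the distance $d$ to $M$ has the following properties:
\begin{itemize}
\item $d<r$ on $Y$, and $\{d\leq s\}$ is compact for every $s<r$;
\item $\{d<10\delta\}$ is the collar $M\times[0,10\delta)$, on which $\iota(p,t)=\gamma_p(t)$.
\end{itemize}
The collar itself is a $10\delta$-filling. Every point of an $r$-filling is joined to $M$ by a shortest path, and this path projects to some $\gamma_p$.

Let $e$ be a parallel unit normal field along $\gamma_p|_{[0,\ell]}$, and let $\varphi$ be a function on $[0,\ell]$. Consider a variation with field $\varphi e$ whose initial point moves in $X_0(M)$ and whose final point moves along a geodesic. The second variation of length is
\[
I(\varphi e)=\int_0^\ell\big(\varphi'^2-\varphi^2\sec(\gamma_p'\wedge e)\big)\,dt-\varphi(0)^2\langle\WW e,e\rangle\,.
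\]
For orthonormal fields $e_1,\dots,e_{m+1}$, our hypotheses give
\begin{equation}\label{eq:index}
\frac1{m+1}\sum_{i}I(\varphi e_i)\leq\int_0^\ell(\varphi'^2+\lambda^2\varphi^2)\,dt-\lambda'\varphi(0)^2\,.
\end{equation}

\begin{lem}\label{lem:depth}
There is a constant $D$ such that $d\leq D$ on every $r$-filling. In particular, an $r$-filling with $r>D$ is a filling.
\end{lem}

\begin{proof}
Along a shortest path of length $\ell$, take $\varphi=\sinh\lambda(\ell-t)$ in \eqref{eq:index}. The left-hand side is non-negative, so $\lambda'\leq\lambda\coth\lambda\ell$. If $\lambda=0$, then $\varphi=\ell-t$ gives $\lambda'\leq1/\ell$.
\end{proof}

\subsection*{The flow}
Let $X$ be as in Theorem \ref{thm:DE}. We recall from \cite[Lemma 2.4]{ALM14} that the principal curvatures remain in a closed cone $\Gamma_0\subset\Gamma\cup\{0\}$. Hence the flow is uniformly parabolic and $|\WW|\leq CF$. The minimum of $F$ does not decrease. The inequality $\kappa_1+\dots+\kappa_{m+1}\geq\beta F$ is preserved \cite[Section 2]{AL}. Since $m\leq n-2$, after decreasing $\beta>0$ we have
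\begin{equation}\label{eq:pinch}
\kappa_{n-1}\geq\beta F\qquad\text{and}\qquad H:=\kappa_1+\dots+\kappa_n>0\,.
\end{equation}

We use the standard regularity theory for convex, uniformly parabolic equations \cite{Kr}. A curvature bound in a backward parabolic neighbourhood gives interior $C^{2,a}$ estimates for local graph functions, for some $a>0$. It gives estimates of all orders near points where $F$ is also bounded below. If $F$ vanishes at a point of a $C^2$ limit of such solutions, then by the Harnack inequality it vanishes in a backward neighbourhood of that point.

Let $d(z,t)$ be the distance from $z$ to the complement of the region enclosed by an embedded solution. At a nearest boundary point we have $\WW\leq1/d$, and so $F\leq1/d$. Therefore
\begin{equation}\label{eq:spheres}
0\leq d(z,s)^2-d(z,t)^2\leq2(t-s)\qquad\text{for }s\leq t\,.
\end{equation}

By a \emph{convex ancient solution} we mean a family of open convex sets $K_t\subset\R^{n+1}$, $t\leq0$, whose boundaries are local $C^2$ limits of solutions with curvature in $\Gamma_0$ and $\kappa_{n-1}\geq\beta F$. Such a family either has $F>0$ everywhere, or is a static half-space or slab. Indeed, if $F$ vanishes somewhere, then a boundary component is a fixed hyperplane up to that time. A convex set containing a hyperplane is a half-space or slab, and \eqref{eq:spheres} shows that this situation persists.

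Finally, we need the following consequence of Lynch's interior estimate \cite[Corollary 2.2]{Ly}.

\begin{lem}\label{lem:Lynch}
For each $L>1$ there is a constant $C_L=C_L(f,\Gamma_0)$ with the following property. If $K_t$ is a convex ancient solution and $B_r(z)\subset K_t$, then $F\leq C_L/r$ on $\pd K_t\cap\overline B_{Lr}(z)$.
\end{lem}

\section{Constructing the barrier functions}\label{sec:barrier}

To continue an $r$-filling $Y$ beyond depth $r$, we must decide which parts of its front are to be joined together. We shall do this by comparing local inverses of $\iota$. For each $w\in Y$ with $d(w)\geq5\delta$ we construct a smooth function $u_w$ on the ball $B_\rho(\iota w)\subset N$, and a continuous map
\[
s_w:U_w:=\{u_w<r\}\to Y\,,
\]
with the following properties. The positive constants $\rho,\mu,c,C$ do not depend on $r$, $Y$ or $w$.

\begin{props*}\mbox{}
\begin{enumerate}[(i)]
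\item $u_w(\iota w)=d(w)$, $|\cd u_w|\geq\frac12$, and $\|u_w\|_{C^3}\leq C$;
\item $\tr_P\cd^2(e^{-\mu u_w})\geq c$ on every tangent $(m+1)$-plane $P$;
\item $\iota\circ s_w=\mathrm{id}$, $s_w(\iota w)=w$, $d\circ s_w\leq u_w$, and $|d\circ s_w-d(w)|<\delta$.
\end{enumerate}
\end{props*}

\begin{prop}\label{prop:barrier}
Such $u_w$ and $s_w$ exist.
\end{prop}

\begin{proof}
Put $\ell:=d(w)$. Fix a shortest path $\tilde\gamma$ from $M$ to $w$, and let $\gamma=\gamma_p$ be its projection. Write a small vector $\xi\in T_{\gamma(\ell)}N$ as $\xi=a\gamma'(\ell)+e$ with $e\perp\gamma'(\ell)$, and extend $e$ along $\gamma$ by parallel transport. With $\varphi(t):=e^{\lambda(\ell-t)}$, define
\begin{equation}\label{eq:paths}
\sigma_\xi(t):=\exp_{\gamma(t)}\Big(\varphi(t)e(t)+\big(\tfrac t\ell a+(1-\tfrac t\ell)b\big)\gamma'(t)\Big)\,,\qquad 0\leq t\leq\ell\,.
\end{equation}
Here $b=b(\xi)=O(|\xi|^2)$ is determined by the requirement that $\sigma_\xi(0)=X_0(p_\xi)$ for a point $p_\xi$ near $p$. The path $\sigma_\xi$ ends at $\exp\xi$, and we let $u_w(\exp\xi)$ be its length. This function depends only on $(p,\ell)$, which ranges over the compact set $M\times[5\delta,D]$. It is therefore defined on a ball of uniform radius, with uniformly bounded derivatives.

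At the centre we have $\cd u_w=\gamma'(\ell)$, which gives Property (i) for small $\rho$. Since
\[
\int_0^\ell(\varphi'^2+\lambda^2\varphi^2)\,dt=\lambda(\varphi(0)^2-1)\,,
\]
the inequality \eqref{eq:index} shows that $\tr_P\cd^2u_w\leq-(m+1)(\lambda'-\lambda)$ at the centre, for every $(m+1)$-plane $P\perp\cd u_w$. The trace remains uniformly negative on planes which are nearly orthogonal to $\cd u_w$. On all other planes, $du_w\otimes du_w$ has uniformly positive trace. As
\[
\cd^2(e^{-\mu u_w})=\mu e^{-\mu u_w}\big(\mu\,du_w\otimes du_w-\cd^2u_w\big)\,,
\]
Property (ii) holds at the centre for any large $\mu$. Having fixed $\mu$, we obtain it on the whole ball by decreasing $\rho$.

Suppose now that $\sigma_\xi$ has length less than $r$. We claim that it lifts to a path in $Y$ starting at $p_\xi$. It is $C\rho$-close to $\gamma$ in $C^1$, and we may assume that $C\rho$ is much smaller than $\delta$. For $t\leq\delta$ the path lifts to the collar, and $d$ increases along it. For $\delta\leq t\leq\ell-\frac\delta4$, the exponential map of $Y$ at $\tilde\gamma(t)$ is defined on the ball of radius $\frac\delta4$, so \eqref{eq:paths} itself defines the lift. The remaining piece has length less than $\frac\delta2$, so its lift stays within distance $\delta$ of $w$ and cannot reach $M$. Nor can it leave every compact set, because the total length is less than $r$. This proves the claim. Let $s_w(\exp\xi)$ be the endpoint of the lift. It depends continuously on $\xi$ and satisfies Property (iii).
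\end{proof}

We take $\mu$ so large that $\cd^2(e^{-\mu d})$ also has positive trace on all $(m+1)$-planes in the collar. This is possible because the slices of the collar are $(m+1)$-convex.

The next lemma is the only place in the construction where we use $m\leq n-2$.

\begin{lem}\label{lem:local}
There are constants $\eta$ and $\eps$, independent of $r$ and $Y$, with $0<6\eps<\eta\ll\rho$ and the following property. Let $w_1,w_2,w_3\in Y$ satisfy $d(w_i)\geq5\delta$, and suppose that $y\in N$ lies in all three balls $B_{3\eps}(\iota w_i)$. Then
\begin{enumerate}[(a)]
\item $U_{w_1}\cap U_{w_2}\cap U_{w_3}$ meets $B_\eta(y)$;
\item any two points of $U_{w_1}\cap U_{w_2}\cap B_{2\eta}(y)$ are joined by a path in $U_{w_1}\cap U_{w_2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in normal coordinates $z$ centred at $y$, and use Euclidean derivatives. Let $v_i$ be the positive multiple of $e^{-\mu r}-e^{-\mu u_{w_i}}$ whose gradient $p_i$ at the origin has unit length. Then $U_{w_i}=\{v_i<0\}$. On a ball of uniform radius we have, with new constants,
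\[
v_i(0)\leq C\eps\,,\qquad|Dv_i|+|D^2v_i|+|D^3v_i|\leq C\,,\qquad\tr_PD^2v_i\leq-c
\]
for all $(m+1)$-planes $P$. We choose $\eta$ in the proof of (b), and then $\eps$ in the proof of (a).

(b) Let $z_1,z_2$ be the two points. We shall find paths $z_k(t)$, $0\leq t\leq\tau$, starting at $z_k$, such that
\begin{equation}\label{eq:descent}
v_i(z_k(t))\leq v_i(z_k)-c_1t^2\quad(i,k=1,2)\,,\qquad|z_1(\tau)-z_2(\tau)|\leq C\eta\,.
\end{equation}
The constants $c_1,\tau>0$ will be independent of $\eta$. If $\eta$ is small compared with $c_1\tau^2$, then both $v_i$ are negative on the segment from $z_1(\tau)$ to $z_2(\tau)$, and (b) follows.

Let $\theta>0$ be a small constant, and suppose first that $|p_1+p_2|<\theta$. Write $S_i:=D^2v_i(0)$. The form $S_1+S_2$ has uniformly negative trace on every $(m+1)$-plane, and $p_1^\perp$ has dimension $n\geq m+2$. So there is a two-dimensional subspace $E\subset p_1^\perp$ on which $S_1+S_2\leq-c_2$, for a uniform $c_2>0$. For $e\in E$ set
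\[
e_k:=e-\frac{Dv_1(z_k)\cdot e}{Dv_1(z_k)\cdot p_1}\,p_1\,.
\]
Then $Dv_1(z_k)\cdot e_k=0$ and $|e_k-e|\leq C\eta|e|$. Two homogeneous linear inequalities on a plane always have a non-zero solution. We can therefore choose a unit vector $e\in E$ such that $Dv_2(z_k)\cdot e_k\leq0$ for both $k=1,2$. Define
\[
z_k(t):=z_k+te_k+\tfrac14t^2(S_2-S_1)(e,e)\,p_1\,.
\]
Since $p_1\cdot p_2=-1+O(\theta)$, Taylor's theorem gives
\[
v_i(z_k(t))\leq v_i(z_k)+\tfrac14t^2(S_1+S_2)(e,e)+Ct^2(\theta+\eta+t)
\]
for $i=1,2$. This implies \eqref{eq:descent} if $\theta$, $\tau$ and $\eta$ are small. We now fix $\theta$.

If instead $|p_1+p_2|\geq\theta$, let $e$ be the unit vector opposite to $p_1+p_2$. Then $p_i\cdot e\leq-\theta/2$, and the paths $z_k+te$ satisfy \eqref{eq:descent} after decreasing $c_1$, $\tau$ and $\eta$.

(a) For $q>0$ consider
\[
g_q:=\frac1q\log\big(e^{qv_1}+e^{qv_2}+e^{qv_3}\big)\,.
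\]
At any point, the subspace on which $dv_1=dv_2=dv_3$ has dimension at least $n-1\geq m+1$. On this subspace $D^2g_q$ is a convex combination of the $D^2v_i$, so it has trace at most $-c$ on some $(m+1)$-plane. Hence, for a uniform $c_3>0$, the function $g_q+c_3|z|^2$ has no local minimum. Its minimum over $\{|z|\leq\eta/2\}$ is therefore attained on the boundary. Letting $q\to\infty$, we find a point with $|z|=\eta/2$ at which
\[
\max_iv_i(z)\leq C\eps-\tfrac14c_3\eta^2\,.
\]
This is negative if $\eps$ is small.
\end{proof}

By Property (i), we may also assume that
\begin{equation}\label{eq:deep}
B_{3\eps}(\iota w)\subset U_w\qquad\text{whenever}\qquad 5\delta\leq d(w)\leq r-\delta\,,
\end{equation}
and that $\eps<\delta$.

\section{Proof of Theorem \ref{thm:fill}}

By Lemma \ref{lem:depth}, a filling is obtained from the collar by applying the following proposition finitely many times.

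\begin{prop}\label{prop:extend}
Every $r$-filling $Y$ is the part $\{d<r\}$ of an $(r+\eps)$-filling.
\end{prop}

\begin{proof}
Let $J:=\{w\in Y:d(w)>r-4\delta\}$, and write $B_w:=B_{3\eps}(\iota w)$ for $w\in J$. We first glue these balls to one another. For $y\in B_w\cap B_{w'}$, declare that $(w,y)\sim(w',y)$ if $s_w$ and $s_{w'}$ agree at some point of $U_w\cap U_{w'}\cap B_\eta(y)$.

Two local inverses of $\iota$ which agree at one point of a path agree along the whole path. So by Lemma \ref{lem:local}(b),
\begin{equation}\label{eq:agree}
(w,y)\sim(w',y)\quad\Longrightarrow\quad s_w=s_{w'}\ \text{ on }\ U_w\cap U_{w'}\cap B_{2\eta}(y)\,.
\end{equation}
Lemma \ref{lem:local}(a) now shows that $\sim$ is reflexive and transitive. It also shows that the relation does not depend on the point $y\in B_w\cap B_{w'}$: for another such point $y'$, the set $U_w\cap U_{w'}\cap B_\eta(y')$ is non-empty and lies in $B_{2\eta}(y)$. Thus two balls are glued either along their whole intersection or not at all. It follows that
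\[
Q:=\Big(\bigsqcup_{w\in J}B_w\Big)\Big/\sim
\]
is a Hausdorff manifold, in which each $B_w$ is openly embedded, and that the projection $Q\to N$ is a local diffeomorphism.

Next we glue $Q$ to $Y$. Let $O\subset Q$ be the open set of classes having a representative $(w,y)$ with $y\in U_w$, and define $\Phi[w,y]:=s_w(y)$ on $O$. This map is well defined by \eqref{eq:agree}, and injective by the definition of $\sim$. It is thus an open embedding in the interior of $Y$, and its image contains $J$. Let $Y^+$ be the result of gluing $Q$ to $Y$ by $\Phi$.

To see that $Y^+$ is Hausdorff, we check that the graph of $\Phi$ is closed. Suppose that $q_l\in O$, $q_l\to q=[w,y]$ and $\Phi(q_l)\to w_*$. If $w_*\in J$, then $q_l\to\Phi^{-1}(w_*)$, so that $q=\Phi^{-1}(w_*)$. Otherwise $d(w_*)\leq r-4\delta$. For large $l$ we can write $q_l=[w,y_l]=[w_l,y_l]$ with $y_l\in U_{w_l}$. The maps $s_w$ and $s_{w_l}$ agree somewhere, so Property (iii) gives
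\[
d(w)\leq d(w_l)+2\delta\leq d(\Phi(q_l))+3\delta\,.
\]
Hence $d(w)\leq r-\delta$. By \eqref{eq:deep} we have $q\in O$, and so $\Phi(q)=w_*$.

Thus $Y^+$ is a manifold with boundary $M$, immersed in $N$. A path from $M$ of length less than $r$ cannot leave $Y$. So the distance $d$ to $M$ is unchanged on $Y$, and is at least $r$ elsewhere. Let $Z$ be the compact set $\{d=r-\eps\}$. Each $w\in Z$ is the centre of a copy of $B_w$, so the closed ball of radius $\frac52\eps$ about $w$ in $Y^+$ is compact. Finitely many such balls cover the closed $2\eps$-neighbourhood of $Z$, which contains $\{r-\eps\leq d\leq r+\eps\}$. Therefore $\{d\leq r+\eps\}$ is compact, and $\{d<r+\eps\}$ is the required $(r+\eps)$-filling.
\end{proof}

\begin{lem}
The filling is unique.
\end{lem}

\begin{proof}
Given two fillings, choose $\delta$ so small that in both of them $\{d<10\delta\}$ is the collar. It suffices to show that, for any such filling $\Omega$, the part $\{d<r+\eps\}$ is the one produced from $Y:=\{d<r\}$ by Proposition \ref{prop:extend}.

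Since $\Omega$ is compact, all the paths \eqref{eq:paths} lift to it. So $s_w$ extends to a local inverse $\bar s_w:B_\rho(\iota w)\to\Omega$ with $|d\circ\bar s_w-d(w)|<\delta$. Two of these maps agree at $y\in B_w\cap B_{w'}$ if and only if they agree on $B_\eta(y)$. By Lemma \ref{lem:local}(a), this happens if and only if $(w,y)\sim(w',y)$. Hence the $\bar s_w$ embed $Q$ in $\Omega$.

Suppose that $\bar s_w(y)=w_*\in Y$. If $w_*\in J$, then $[w,y]=[w_*,y]$. If not, then $y\in U_w$ by \eqref{eq:deep}. In both cases $\Phi[w,y]=w_*$. So $Y^+$ embeds in $\Omega$. Its image contains $Y$ and the $2\eps$-neighbourhood of $\{d=r-\eps\}$, and hence contains $\{d<r+\eps\}$.
\end{proof}

The last assertion of Theorem \ref{thm:fill} follows by smoothing the distance function, as in \cite{Sh86,Wu}.

\begin{lem}
The filling $\Omega$ has a handle decomposition with handles of index at most $m$.
\end{lem}

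\begin{proof}
Call a smooth function \emph{admissible} if its Hessian has positive trace on every $(m+1)$-plane. The function $\psi:=e^{-\mu d}$ is admissible on the collar $\{d\leq6\delta\}$. At a point $w$ with $d(w)\geq5\delta$, the admissible function $e^{-\mu u_w\circ\iota}$ touches $\psi$ from below. Choose a small closed ball of radius $\tau$ about $w$, and add to this function a small positive multiple of $\frac14\tau^2-\dist(w,\cdot)^2$. The result $\psi_w$ is admissible on the ball, exceeds $\psi$ near $w$, and is less than $\psi$ on the boundary of the ball.

Finitely many of the sets $\{\psi_w>\psi\}$ cover $\{d\geq5\delta\}$. Consider the corresponding functions $\psi_w$, together with $\psi|_{\{d\leq6\delta\}}$. At each interior boundary point of its domain, each of these is strictly less than one of the others. Their regularised maximum \cite[Lemma I.5.18]{De} is therefore smooth on $\Omega$, and equals $\psi$ near $M$. It is admissible, because the regularised maximum is a convex, non-decreasing function of its arguments whose partial derivatives sum to one.

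A small interior perturbation gives an admissible Morse function. It has $M$ as a regular maximum level, and its critical points have index at most $m$.
\end{proof}

This completes the proof of Theorem \ref{thm:fill}.

\begin{proof}[Proof of Corollary \ref{cor:class}]
A manifold immersed in $\R^{n+1}$ with codimension zero is parallelisable, so the condition is necessary. Conversely, a compact parallelisable $(n+1)$-manifold without closed components immerses in $\R^{n+1}$ \cite{Hi}, and so inherits a flat metric. By Sha's theorem \cite{Sh87}, in any Riemannian manifold a handle of index at most $m$ can be attached to a domain with $(m+1)$-convex boundary in such a way that the boundary remains $(m+1)$-convex. Starting from small balls and attaching the handles in turn gives the required immersion.

If the scalar curvature $H^2-|\WW|^2$ is positive, choose $\nu$ so that $H>0$. Then $H>\kappa_n$, so the hypersurface is $(n-1)$-convex.
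\end{proof}

\section{Proof of Theorem \ref{thm:DE}}

Let $(\Omega,\iota)$ be the filling of $X_0$, with its flat metric.

\begin{lem}\label{lem:lift}
The map $X$ lifts to an embedding $\tilde X:M\times[0,T)\to\Omega$ which is the identity on $M\times\{0\}$.
\end{lem}

\begin{proof}
Since $F>0$, the map $X$ is a local diffeomorphism, and an injective lift exists for a short time. Suppose that it exists on $M\times[0,t_1)$, with $t_1<T$. It extends continuously to time $t_1$. For $s<t_1$ the set $\tilde X(M\times[0,s))$ is open and contains $\pd\Omega$, so injectivity prevents $\tilde X(M\times\{t_1\})$ from meeting it. In particular, the lift continues past $t_1$ as a local diffeomorphism.

Suppose that $\tilde X(p,t_1)=\tilde X(q,t_1)$ with $p\neq q$. The outer sides of the two sheets were swept out just before $t_1$, so they are disjoint. The sheets are therefore tangent, with opposite normals and $\WW_p+\WW_q\leq0$. This contradicts $H>0$. So the lift is injective up to time $t_1$, and by compactness for a little longer.
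\end{proof}

Put $\Omega_t:=\Omega\setminus\tilde X(M\times[0,t))$ and $M_t:=\pd\Omega_t$, and let $\dist_t$ be the length metric of $\Omega_t$. For $t\geq T/2$, the domain $\Omega_t$ lies at least a fixed distance $r_*>0$ from $\pd\Omega$. The map $\iota$ identifies the ball of radius $r_*$ about any point of $\Omega_t$ with a Euclidean ball. At small scales we may therefore treat the solution as an embedded solution in $\R^{n+1}$.

The inscribed radius is continuous under local $C^2$ convergence of domains. Indeed, a limit of inscribed balls is inscribed, and a strictly smaller tangent ball remains inscribed under perturbation.

\begin{lem}\label{lem:nomin}
Let $t\geq T/2$. The function $\bar r(\cdot,t)$ has no local minimum at a point where $\bar r<r_*/4$ and $\bar r\kappa_n<1$.
\end{lem}

\begin{proof}
Suppose that $x$ is such a minimum, and put $r:=\bar r(x,t)$ and $z:=x-r\nu(x)$. Since $r\kappa_n<1$, the ball $B_r(z)$ touches $M_t$ at a second point $y$. The parallel hypersurface $S:=\{x'-r\nu(x'):x'\text{ near }x\}$ is smooth. Its mean curvature at $z$, with respect to $\nu(x)$, is
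\[
\sum_i\frac{\kappa_i}{1-r\kappa_i}\geq H(x)\,.
\]
Every point of $S$ is the centre of a ball of radius $r$ in $\Omega_t$. So the translate $S+(y-z)$ lies in $\Omega_t$ and touches $M_t$ at $y$. Since $\nu(y)=(y-z)/r$ and $y\neq x$, this forces $\nu(y)=-\nu(x)$. But then $H(y)\leq-H(x)$, contrary to \eqref{eq:pinch}.
\end{proof}

We next prove the required estimates on convex ancient solutions (cf.\ \cite{BLL} for the mean curvature flow, and \cite{SZ} for other speeds).

\begin{lem}\label{lem:ancient}
There is a constant $\Lambda=\Lambda(f,\Gamma_0,\beta)$ such that every convex ancient solution with $F>0$ satisfies
\begin{enumerate}[(i)]
\item $F\leq\Lambda/r$ on $\pd K_t\cap\overline B_{2r}(z)$ whenever $B_r(z)\subset K_t$;
\item $\bar rF\geq1/\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Lemma \ref{lem:Lynch}. If (ii) fails, there are solutions $K^j_t$ and points $x_j\in\pd K^j_0$ with $\bar r(x_j,0)=1$ and $F(x_j,0)\to0$. Centre the inscribed balls at the origin. By Lemma \ref{lem:Lynch}, a subsequence converges to a convex ancient solution having a point where $F=0$ and $\bar r=1$. After a rotation, the limit is the slab $\{|x_{n+1}|<1\}$.

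Thus $K^j:=K^j_0$ lies between two hyperplanes which converge to $\{x_{n+1}=\pm1\}$. It is the region between the graphs of a convex and a concave function, defined on its projection to $\R^n$. This projection is not all of $\R^n$. Otherwise the difference of the two functions would be positive and concave on $\R^n$, hence constant, and $F$ would vanish. Let $R_j$ be the distance from the origin to the boundary of the projection. Then $R_j\to\infty$, and a subsequence of $R_j^{-1}K^j$ converges to a convex set $Z\subset\R^n\times\{0\}$. This set contains the unit ball of $\R^n$ and has a relative boundary point at distance one from the origin.

Let $\chi\geq0$ be a continuous, compactly supported function of $(x,\nu)\in\R^{n+1}\times S^n$. We require it to vanish where $\nu=\pm e_{n+1}$, and to be positive at all other points with $|x|\leq2$. Let $\Theta_i(K)$ be the integral of $\chi$ against the $i$-th support measure of a convex set $K$. It is continuous under local Hausdorff convergence \cite[Theorem 4.2.1]{Sc}. For smooth $K$, the quantities $\Theta_n$, $\Theta_{n-1}$ and $\Theta_{n-2}$ are fixed positive multiples of
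\[
\int_{\pd K}\chi\,,\qquad\int_{\pd K}\chi H\,,\qquad\int_{\pd K}\chi\sum_{i<k}\kappa_i\kappa_k\,.
\]
On our solutions $H^2\leq C\kappa_{n-1}\kappa_n$, by \eqref{eq:pinch}. The Cauchy--Schwarz inequality gives $\Theta_{n-1}^2\leq C\,\Theta_n\Theta_{n-2}$ for $R_j^{-1}K^j$, and hence for $Z$. However, $\Theta_n(Z)=0$, since the faces of $Z$ have vertical normals, while $\Theta_{n-1}(Z)>0$, since $Z$ has an edge. This is a contradiction.
\end{proof}

Increase $\Lambda$ so that $|\WW|\leq\Lambda F$ on $\Gamma_0$. We say that the solution is \emph{$R$-controlled} at time $t$ if
\begin{enumerate}[(A)]
\item $F(x,t)\leq2\Lambda/r$ whenever $r\leq R$, $B_r(z)\subset\Omega_t$ and $\dist_t(x,z)<2r$;
\item $\bar rF\geq1/(2\Lambda)$ at all points of $M_t$ where $\bar r<R$.
\end{enumerate}
For $s<t$, the domain $\Omega_s$ contains $\Omega_t$ and the trajectories of the flow between these times. So if (A) holds up to time $t$ and $\dist_t(x,z)\leq(2-\theta)r$, then $F\leq2\Lambda/r$ on a backward parabolic neighbourhood of $(x,t)$ of radius $c(\theta)r$. We also note that (B) implies
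\begin{equation}\label{eq:collar}
\bar r\geq\min\{R,(2\Lambda F)^{-1}\}\,.
\end{equation}

\begin{prop}\label{prop:compact}
Let $t_j\to T$ and $r_j\to0$, and suppose that the solution is $r_j$-controlled on $[0,t_j]$. Suppose that $B_{r_j}(z_j)\subset\Omega_{t_j}$, and that $x_j\in M_{t_j}$ satisfies $\dist_{t_j}(x_j,z_j)\leq2r_j$. Rescale parabolically by $r_j^{-1}$ about $(z_j,t_j)$. Then, along a subsequence, the sheets through $x_j$ converge locally in $C^2$ to the boundary of a convex ancient solution $K_t\supset B_1(0)$, and $\bar r(x_j,t_j)/r_j$ converges to the inscribed radius at the limit point.
\end{prop}

\begin{proof}
Let $\Omega^j_t$ be the rescaled domains. They lie in Euclidean balls whose radii tend to infinity, and they are $1$-controlled. Let $d_j(\cdot,t)$ be the distance to the complement of $\Omega^j_t$. By \eqref{eq:spheres}, a subsequence of the $d_j$ converges locally uniformly on $\R^{n+1}\times(-\infty,0]$ to a function $d$. Let $K_t$ be the component of $\{d(\cdot,t)>0\}$ containing the origin. On $K_t$, the function $d(\cdot,t)$ is the distance to $\pd K_t$.

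Call $y\in\pd K_t$ \emph{regular} if there is a ball $B_r(w)\subset K_t$ with $r<1$, $|y-w|<2r$ and $[w,y)\subset K_t$. Any point touched by a ball in $K_t$ is regular.

\emph{Step 1. Near a regular point $y$, a sheet of $\pd\Omega^j_t$ converges in $C^2$ to a solution $\Sigma$ with $\WW\geq0$, which passes through $y$ and has an inner collar in $K_t$.}

Take $y'\in[w,y)$ at a small distance $\tau$ from $y$, and let $y_j\in\pd\Omega^j_t$ be nearest to $y'$. The distance from $w$ to $y_j$ within $\Omega^j_t$ is at most $|y-w|+o(1)$. So (A) bounds the curvature on a parabolic neighbourhood of $y_j$. By \eqref{eq:collar}, the sheet through $y_j$ has an inner collar in $\Omega^j_t$. The sizes of the neighbourhood and of the collar are independent of $j$ and $\tau$. A subsequence of these sheets converges in $C^2$, and the limit has $\WW\geq0$ by Theorem \ref{thm:known}. If $\tau$ is small, then $y'$ lies in the limiting collar. So the collar lies in $K_t$, and $y\in\Sigma$.

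\emph{Step 2. $K_t$ is convex.}

Let $w\in K_t$, and let $y$ be a nearest boundary point. By Step 1, $\pd K_t$ contains a locally convex hypersurface through $y$. Therefore
\[
d(w',t)\leq\langle y-w',\nu(y)\rangle
\]
for $w'$ near $w$, with equality at $w$. It follows that $d(\cdot,t)$ is concave on every segment in $K_t$. On such a segment it is thus bounded below by its values at the ends. So the set of points joined to a given point by a segment in $K_t$ is closed in $K_t$, as well as open.

\emph{Step 3. Every point $y\in\pd K_t$ is regular.}

It suffices to show that the tangent cone $K^*$ of $K_t$ at $y$ is a half-space. We use Hamilton's argument for excluding cones. Rescale about $(y,t)$ by factors which tend to infinity sufficiently slowly. This exhibits $K^*$, with vertex at the origin, as the final slice of a new limit. Step 1 applies to this limit, and (A) and (B) now hold at all scales.

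Suppose that $K^*$ is not a half-space, and let $y^*$ be a boundary point touched by a ball in $K^*$. Then $y^*$ is not the vertex, and its inscribed radius is finite. By (B) we have $F(y^*)>0$, so the limit is smooth near $y^*$. Let $h$ be its second fundamental form, and let $e$ be the unit radial vector at $y^*$. Then $\WW e=0$ at the final time, and $h\geq0$ at earlier times, so $\pd_th(e,e)\leq0$. On the other hand, $F$ is homogeneous of degree $-1$ along the rays of the cone, which are geodesics. Hence
\[
\pd_th(e,e)=\cd^2F(e,e)-F|\WW e|^2=\frac{2F}{|y^*|^2}>0\,,
\]
a contradiction.

Since $d_j$ converges locally uniformly in space-time, Step 1 applies equally to slices at a sequence of times tending to $t$. The bounds are therefore locally uniform in time. The sheets constructed near different points of $\pd K_t$ fit together, because each has an inner collar in $\Omega^j_t$. On any compact set, these collars and a compact subset of $K_t$ fill the whole inner side of the resulting sheet. A path of bounded length in $\Omega^j_0$ starting at the origin cannot cross that sheet, so $x_j$ lies on it. The convergence of the inscribed radii follows.
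\end{proof}

\begin{prop}\label{prop:control}
There is an $R>0$ such that the solution is $R$-controlled on $[0,T)$.
\end{prop}

\begin{proof}
Suppose not, and let $R_j\to0$. There is a first time $t_j$ at which one of the following occurs:
\begin{enumerate}[(a)]
\item there are $r_j\leq R_j$, $B_{r_j}(z_j)\subset\Omega_{t_j}$ and $x_j\in M_{t_j}$ with $\dist_{t_j}(x_j,z_j)\leq2r_j$ and $F(x_j,t_j)\geq2\Lambda/r_j$;
\item there is a point of $M_{t_j}$ with $\bar r\leq R_j$ and $\bar rF\leq1/(2\Lambda)$.
\end{enumerate}
By continuity, the solution is $R_j$-controlled on $[0,t_j]$. Since it is smooth before time $T$, we have $t_j\to T$.

If (a) occurs infinitely often, Proposition \ref{prop:compact} gives a convex ancient solution with $B_1(0)\subset K_0$ and $F\geq2\Lambda$ at a point of $\overline B_2(0)$. This contradicts Lemma \ref{lem:ancient}(i).

In case (b), let $x_j$ minimise $\bar r$ on the compact set $\{\bar rF\leq1/(2\Lambda)\}\subset M_{t_j}$, and put $r_j:=\bar r(x_j,t_j)\leq R_j$. On this set $\bar r\kappa_n\leq\frac12$. By Lemma \ref{lem:nomin}, $x_j$ is not an interior point of the set, so $r_jF(x_j,t_j)=1/(2\Lambda)$. Apply Proposition \ref{prop:compact} to the inscribed balls at $x_j$. The limit has a point with $\bar r=1$ and $F=1/(2\Lambda)>0$. This contradicts Lemma \ref{lem:ancient}(ii).
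\end{proof}

We can now prove Theorem \ref{thm:DE}. It suffices to consider $t\geq T/2$, and we may decrease $R$ so that $R^2\ll T$. Given $(x,t)$, set
\[
r:=\min\{R,(2\Lambda F(x,t))^{-1}\}\,.
\]
Since $F$ has a positive lower bound, $rF(x,t)\geq\alpha$ for a fixed $\alpha>0$. By \eqref{eq:collar}, a ball of radius $r$ in $\Omega_t$ touches $M_t$ at $x$, which proves $\bar r\geq\alpha/F$. By (A), we have $F\leq2\Lambda/r$ on a backward parabolic neighbourhood of $(x,t)$ of radius comparable to $r$. As $rF(x,t)\geq\alpha$, the regularity theory recalled in Section \ref{sec:prelims} gives
\[
|\cd^l\WW|(x,t)\leq Cr^{-l-1}\leq C_lF(x,t)^{l+1}\,.
\]
This completes the proof of Theorem \ref{thm:DE}.

For Corollary \ref{cor:blowup}, apply Proposition \ref{prop:compact} to the balls of radius $r_j=\alpha/F(x_j,t_j)$ which touch at $x_j$. The limit has $F>0$ at one point, and hence everywhere, so the convergence is smooth. The two inequalities pass to the limit from Theorems \ref{thm:DE} and \ref{thm:known}.

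\begin{thebibliography}{99}

\bibitem{An94} B. Andrews, \emph{Contraction of convex hypersurfaces in Riemannian spaces}, J. Differential Geom. 39 (1994), 407--431.

\bibitem{AL} B. Andrews and M. Langford, \emph{Cylindrical estimates for hypersurfaces moving by convex curvature functions}, Anal. PDE 7 (2014), 1091--1107.

\bibitem{ALM13} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 23--32.

\bibitem{ALM14} B. Andrews, M. Langford and J. McCoy, \emph{Convexity estimates for hypersurfaces moving by convex curvature functions}, Anal. PDE 7 (2014), 407--433.

\bibitem{BL} T. Bourni and M. Langford, \emph{Type-II singularities of two-convex immersed mean curvature flow}, arXiv:1605.09609.

\bibitem{BLL} T. Bourni, M. Langford and S. Lynch, \emph{Collapsing and noncollapsing in convex ancient mean curvature flow}, arXiv:2106.06339.

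\bibitem{BH} S. Brendle and G. Huisken, \emph{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds}, Invent. Math. 210 (2017), 559--613.

\bibitem{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Universit\'e de Grenoble, 2012.

\bibitem{Es} J.-H. Eschenburg, \emph{Local convexity and nonnegative curvature: Gromov's proof of the sphere theorem}, Invent. Math. 84 (1986), 507--522.

\bibitem{Gr} M. Gromov, \emph{Sign and geometric meaning of curvature}, Rend. Sem. Mat. Fis. Milano 61 (1991), 9--123.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem{Hi} M. Hirsch, \emph{On imbedding differentiable manifolds in Euclidean space}, Ann. of Math. 73 (1961), 566--571.

\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Mean curvature flow with surgeries of two-convex hypersurfaces}, Invent. Math. 175 (2009), 137--221.

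\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{Kr} N. V. Krylov, \emph{Nonlinear elliptic and parabolic equations of the second order}, Reidel, 1987.

\bibitem{LM} B. Lambert and E. M\"ader-Baumdicker, \emph{A note on Alexandrov immersed mean curvature flow}, J. Geom. Anal. 34 (2024).

\bibitem{LyT} S. Lynch, \emph{Convexity and gradient estimates for fully nonlinear curvature flows}, thesis, Universit\"at T\"ubingen, 2020.

\bibitem{Ly} S. Lynch, \emph{Uniqueness of convex ancient solutions to hypersurface flows}, J. Reine Angew. Math. 788 (2022), 189--217; arXiv:2103.02314.

\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

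\bibitem{Sh86} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. 83 (1986), 437--447.

\bibitem{Sh87} J.-P. Sha, \emph{Handlebodies and $p$-convexity}, J. Differential Geom. 25 (1987), 353--361.

\bibitem{SZ} W. Sheng and Y. Zhu, \emph{Past swept domains and interior noncollapsing of convex ancient flows with an elliptic homogeneous speed}, arXiv:2612.05324.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Mean convex flows with surgery}, arXiv:2606.00964.

\bibitem{Wu} H. Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. 36 (1987), 525--548.

\end{thebibliography}

\end{document}
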